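\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsfonts,a4}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\NS}{\operatorname{NS}}
\newcommand{\pr}{\operatorname{pr}}

\begin{document}

\title[Eigenvalues on transcendental cohomology]{The eigenvalues of a rational self map on transcendental cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound from both sides the eigenvalues of a dominant rational self map on the transcendental part of $\ell$-adic cohomology, in every dimension and characteristic. In the middle degree the bounds coincide, giving a Riemann hypothesis for maps which need not preserve any polarization. The proof rests on a positivity property of motivated cycles, which we deduce from the hard Lefschetz theorem.
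\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth connected projective variety of dimension $d$ over an algebraically closed field $k$, and let $f:X\dashrightarrow X$ be a dominant rational map. For an ample class $h$, the dynamical degrees
\[
\lambda_i=\lim_{n\to\infty}\big((f^n)^*h^i\cdot h^{d-i}\big)^{1/n},\qquad 0\le i\le d,
\]
exist and form a log-concave sequence, with $\lambda_0=1$ and $\lambda_d=\deg f$ (\cite{Tr20}, \cite{Dang}). Over $\C$ they control each Hodge component separately: the growth rate on $H^{p,q}$ is at most $\sqrt{\lambda_p\lambda_q}$ (\cite{Dinh}, Proposition 5.8). In particular the eigenvalues on holomorphic forms are usually much smaller than those on algebraic classes. This rests on Hodge--Riemann positivity, whose analogue in characteristic $p$ is one of the standard conjectures \cite{Gr}.

Esnault and Srinivas \cite{ES} found an $\ell$-adic form of this phenomenon. They showed that an automorphism of a surface has finite order on the orthogonal complement of the N\'eron--Severi group. Their proof goes through the classification of surfaces and lifts K3 surfaces to characteristic zero, and they point out that the statement should follow from the standard conjectures. The work which followed in higher dimension (\cite{Shu}, \cite{Tr25}, \cite{Xie}) compares the spectral radius on cohomology with the dynamical degrees. Here we return to the transcendental eigenvalues, for rational maps in all dimensions.

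Fix a prime $\ell$ invertible in $k$, and write $H^i(X)=H^i_{\text{\'et}}(X,\Q_\ell)$, with Tate twists trivialized. For $1\le i\le d$ let
\[
T^i(X)\subseteq H^i(X)
\]
be the space of classes whose pullback to every smooth projective variety of dimension less than $i$ is zero. Thus $T^1(X)=H^1(X)$, and $T^2(X)=\NS(X)^\perp$ for a surface. Over $\C$ its complexification contains $H^{i,0}$. The map $f$ acts on $T^i(X)$, compatibly with iteration (Lemma \ref{functor}). The eigenvalues lie in the field $\overline\Q\subset\overline\Q_\ell$ of algebraic numbers.

\begin{thm}\label{main}
There is an embedding $\tau:\overline\Q\hookrightarrow\C$, depending only on $k$ and $\ell$, such that for all $X$, $f$ and $i$, every eigenvalue $\alpha$ of $f^*$ on $T^i(X)$ satisfies the following.
\begin{enumerate}
\item[(1)] $\lambda_d/\lambda_{d-i}\le|\tau\alpha|^2\le\lambda_i$.
\item[(2)] If $i=d$, then $|\tau\alpha|^2=\deg f$.
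\end{enumerate}
If $\alpha$ occurs on a stable subspace of $T^i(X)$ where $f^*$ has a rational characteristic polynomial, then these hold for every embedding $\tau$.
\end{thm}

Both bounds in (1) are attained (Example \ref{sharp}). They come from an inequality for arbitrary effective correspondences, Theorem \ref{CS}, which for curves is the Castelnuovo--Severi bound in Weil's proof of the Riemann hypothesis.

If $X$ is defined over $\F_q$, let $H^i_{<1}(X)$ be the sum of the generalized eigenspaces of the geometric Frobenius for those eigenvalues which are not divisible by $q$ as algebraic integers. This subspace does not depend on the model. The generalized Tate conjecture predicts that it is all of $T^i(X)$.

\begin{cor}\label{finite}
Let $k=\overline\F_p$.
\begin{enumerate}
\item[(1)] Every complex root $\alpha$ of the characteristic polynomial of $f^*$ on $H^i_{<1}(X)$ satisfies $\lambda_d/\lambda_{d-i}\le|\alpha|^2\le\lambda_i$.
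\item[(2)] If $f$ is birational, its eigenvalues on $H^d_{<1}(X)$ are roots of unity. A subgroup of finite index in $\operatorname{Bir}(X)$ acts unipotently on this space.
\end{enumerate}
For a surface over any $k$, the same statements hold on $\NS(X)^\perp$, with $i=2$.
\end{cor}

The constraints in \cite{Shu} come from the positivity of numbers of fixed points. Ours come from the positivity of a quadratic form, as in Serre's K\"ahler analogue of the Weil conjectures \cite{Se}. We show that the $\ell$-adic intersection numbers of Andr\'e's motivated cycles \cite{An} can be mapped to a real closed field so that the Hodge form becomes positive semidefinite (Theorem \ref{order}). This includes the semidefiniteness predicted by the standard conjecture of Hodge type. That conjecture is classical for surfaces, and is now known for abelian varieties (see \cite{Mi}). We need the statement for motivated cycles, because the adjoint of a correspondence is not known to be algebraic, and we prove it in full. The use of hard Lefschetz on an auxiliary projective bundle goes back to Bloch and Gieseker \cite{BG}; see also \cite{RT}.

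The closest earlier result is due to Xie \cite{Xie}. For a surjective morphism he proves $|\alpha|^2\le\lambda_{\lfloor i/2\rfloor}\lambda_{\lceil i/2\rceil}$ on all of $H^i(X)$, and hence the Riemann hypothesis for polarized endomorphisms. By log-concavity the bound $\lambda_i$ is at least as strong, and often much stronger. For a surface automorphism of positive entropy, Xie's theorem gives $|\alpha|\le\lambda_1$ on $T^2(X)$, whereas Theorem \ref{main} gives $|\alpha|=1$. Our results concern eigenvalues only. We do not prove semisimplicity, so we do not recover the finite order asserted in \cite{ES}.

\section{An ordering of the motivated intersection numbers}\label{sec2}

This section constructs the ordered field which will replace the real numbers in Section \ref{sec3}.

A \emph{variety} is smooth, connected and projective over $k$. Divisor classes and algebraic classes have rational coefficients. A \emph{polarized variety} carries an ample class $L$, and a product carries the sum of the polarizations. We use the weak Lefschetz theorem, and the hard Lefschetz theorem (\cite{De2}, 4.1.1). We also use the following results of Katz and Messing (\cite{KM}, Theorem 2). Over $\overline\F_p$ the K\"unneth projectors are algebraic. Over any field, by specialization, an integral cycle of dimension $d$ on $X\times X$ has an integral characteristic polynomial on each $H^i(X)$.

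Let $X$ be polarized of dimension $d$. Complete $L$ to an $\mathfrak{sl}_2$-triple with lowering operator $\Lambda$, and put $w=e^{L}e^{-\Lambda}e^{L}$. If $x\in H^i(X)$ is primitive and $n=d-i$, then
\[
w\big(L^jx/j!\big)=(-1)^jL^{n-j}x/(n-j)!.
\]

\begin{defn}
The \emph{Hodge form} on $H^i(X)$ is $(x,y)=\epsilon_i\int_Xx\cdot wy$, where $\epsilon_i=(-1)^{i(i+1)/2}$. Different degrees are declared orthogonal.
\end{defn}

The Lefschetz decomposition is orthogonal for this form. For primitive $x,y\in H^i(X)$ we have
\begin{equation}\label{form}
\Big(\frac{L^jx}{j!},\frac{L^jy}{j!}\Big)=\frac{\epsilon_i}{j!\,(n-j)!}\int_XL^nxy .
\end{equation}
So the form is nondegenerate and $(-1)^i$-symmetric, and $w$ is an isometry. Rescaling $L$ multiplies the form on each $H^i(X)$ by a positive rational number. Since $w$ is multiplicative on products and $\epsilon_{i+j}=(-1)^{ij}\epsilon_i\epsilon_j$, we have
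\begin{equation}\label{mult}
(x\otimes y,\,x'\otimes y')=(x,x')(y,y').
\end{equation}

\begin{defn}[cf.\ \cite{An}]
The \emph{motivated classes} are those obtained from algebraic classes, and from the correspondences $\Lambda$ of polarized varieties, by sums, products, pullbacks and pushforwards. Let $R\subseteq\Q_\ell$ be the ring of motivated classes on a point.
\end{defn}

The operator $w$ and the K\"unneth projectors are polynomials in $L$ and $\Lambda$, so they are motivated. It follows that the adjoint $u^\dagger$ of a motivated map $u:H^i(X)\to H^j(Y)$ for the Hodge forms is motivated, and that traces of motivated endomorphisms lie in $R$.

\begin{lem}\label{trace}
Let $u,v:H^i(X)\to H^j(Y)$ be linear maps with $i\equiv j\pmod 2$, viewed as classes on $X\times Y$. Then $\Tr(u^\dagger v)=(u,v)$.
\end{lem}

\begin{proof}
Let $u=x_1\otimes y_1$ and $v=x_2\otimes y_2$, and put $x_a'=\epsilon_iw^{-1}x_a$. Then $v(x)=(x,x_2')y_2$ and $u^\dagger(y)=(y_1,y)x_1'$. The trace is $(x_1',x_2')(y_1,y_2)$, which is $(u,v)$ by \eqref{mult}.
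\end{proof}

The next lemma is the argument of \cite{BG}.

\begin{lem}\label{mixed}
If $\omega_1,\dots,\omega_e$ are ample classes on a variety $W$ of dimension $n$, then multiplication by $\omega_1\cdots\omega_e$ is injective on $H^{n-e}(W)$.
\end{lem}

\begin{proof}
We may assume that $\omega_j=c_1(L_j)$. The tautological class $\zeta$ on $P=\bP(\bigoplus L_j)$ is ample, and $\prod(\zeta-\omega_j)=0$. Hence $\zeta\gamma=\pm\omega_1\cdots\omega_e$, where $\gamma$ is a monic polynomial of degree $e-1$ in $\zeta$. If $\omega_1\cdots\omega_ex=0$, then $\zeta$ kills $\gamma x\in H^{\dim P-1}(P)$. So $\gamma x=0$ by hard Lefschetz, and $x=0$.
\end{proof}

We now turn this nonvanishing statement into an inequality.

\begin{prop}\label{index}
Let $W$ be a variety of dimension $n$, let $\omega$ be an ample class and $D$ a divisor class, and let $0\ne\beta\in H^{n-2}(W)$. Suppose that
\[
\omega D\beta=0,\qquad D^2\beta=\lambda\,\omega^2\beta
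\]
with $\lambda\in\Q$. Then $\lambda\le0$.
\end{prop}

\begin{proof}
Suppose $\lambda>0$. After rescaling, $\omega$ and $D$ are integral and $\omega\pm D$ are ample. Choose an integer $m>1/\lambda$. On $W^m$, let $x$ and $y$ be the sums of the $m$ pullbacks of $\omega$ and of $D$ respectively. Let $P=\bP(\sO(y)\oplus\sO(-y))$, with tautological class $\zeta$, so that $\zeta^2=y^2$. The classes $x+b\zeta$ with $b\in\Q\cap(0,1]$ are ample. We call them \emph{admissible}.

The algebra $A=\Q[\omega,D]/(\omega D,\,D^2-\lambda\omega^2)$ has basis $1,\omega,D,\omega^2$ and satisfies Poincar\'e duality. Let $B$ be the subalgebra of $A^{\otimes m}[\zeta]/(\zeta^2-y^2)$ fixed by permutations of the factors and by the simultaneous change of sign of all copies of $D$. It satisfies Poincar\'e duality, with top degree $N=2m+1$, and $B^1$ has basis $x,\zeta$. Normalize its degree map by $\int(\omega^2)^{\otimes m}\zeta=1$. By hypothesis, $c\mapsto c\,\beta^{\otimes m}$ is a well defined map $B\to H^*(P)$ which commutes with $x$ and $\zeta$. It is injective on $B^1$, since $x\beta^{\otimes m}\neq0$ by hard Lefschetz.

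For $\Theta\in B^{N-2}$, let $\delta(\Theta)$ be the determinant of the form $(u,v)\mapsto\int\Theta uv$ on $B^1$.

\emph{Step 1. For products $\Theta$ of admissible classes, $\delta(\Theta)$ takes both signs.} We have $e^{b\zeta}=\cosh(by)+\zeta\int_0^b\cosh(ty)\,dt$. Therefore
\[
\Phi(s,b):=\frac{2^m}{N!}\int(sx+b\zeta)^N=\int_0^b(s^2+\lambda t^2)^m\,dt .
\]
All coefficients of $\Phi$ are nonnegative, so a product of $N$ admissible classes has positive degree. The number $\delta((x+b\zeta)^{N-2})$ is a positive multiple of the Hessian determinant of $\Phi$ at $(1,b)$. By Euler's identity this has the sign of $N\Phi\Phi_{bb}-(N-1)\Phi_b^2$, hence the sign of
\begin{multline*}
(2m+1)\lambda b\int_0^b(1+\lambda t^2)^m\,dt-(1+\lambda b^2)^{m+1}\\
=-1+\sum_{j=0}^m\binom mj\frac{m-j}{(j+1)(2j+1)}(\lambda b^2)^{j+1}.
\end{multline*}
This is negative for small $b$. At $b=1$ it is at least $m\lambda-1>0$.

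\emph{Step 2. The sign is constant on such products.} Let $\omega_1,\dots,\omega_{N-1}$ be admissible. Write $\Omega$ for their product, and $\Omega_j$ for the product with $\omega_j$ omitted. Since we may change one factor at a time, it is enough to show that the $\delta(\Omega_j)$ all have the same sign.

Choose $0\neq v\in B^1$ with $\Omega v=0$. As $\int\Omega\omega_j>0$, the pair $\omega_j,v$ is an orthogonal basis for the form attached to $\Omega_j$, and $\delta(\Omega_j)$ has the sign of $r_j=\int\Omega_jv^2$. If $r_j=0$, then $\Omega_jv=0$ by duality. This contradicts Lemma \ref{mixed} for the class $v\beta^{\otimes m}$ on $P$.

Suppose two of the $r_j$ have opposite signs. Choose positive rational numbers $c_j$ with $\sum c_jr_j=0$, and put $\Theta=\sum c_j\Omega_j$. Both $\Theta v$ and $\Omega\neq0$ lie on the line $v^\perp\subset B^{N-1}$. So $\Theta v+s\Omega=0$ for some $s\in\Q$. If $\xi$ is the class of a point of $\bP^1$, then
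\[
(v+s\xi)\prod_{j=1}^{2m}(\omega_j+c_j\xi)=\Omega v+\xi(\Theta v+s\Omega)=0 .
\]
Thus a product of $2m$ ample classes on $P\times\bP^1$ kills the nonzero class $(v+s\xi)\beta^{\otimes m}$. That class has degree $\dim(P\times\bP^1)-2m$, again contradicting Lemma \ref{mixed}.

The two steps are incompatible, so $\lambda\le0$.
\end{proof}

\begin{prop}\label{blowup}
Let $\omega$ be an ample class on a variety $W$. Let $Z\subset W$ be a smooth closed subscheme, possibly disconnected, of pure dimension $z$ and codimension $e\ge2$, with normal bundle $\mathcal N$. Let $0\ne\beta\in H^z(W)$. Suppose that $\beta|_Z$ is killed by $\omega$ and by $c_j(\mathcal N)$ for all $j\ge1$, and that $[Z]\beta=\mu\,\omega^e\beta$ with $\mu\in\Q$. Then $\mu\ge0$.
\end{prop}

\begin{proof}
Pull everything back to the blow up $\widetilde W$ of $W$ along $Z$, with exceptional divisor $E$. Then $\omega E\beta=0$. By the key formula (\cite{Fu}, Proposition 6.7(a)), the pullback of $[Z]$ is the pushforward from $E$ of $\sum_jc_j(\mathcal N)(-E)^{e-1-j}$. Hence $[Z]\beta=-(-E)^e\beta$.

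Choose a rational $\varepsilon>0$ with $\omega'=\omega-\varepsilon E$ ample. Put $y=-\varepsilon E$, $\nu=-\mu\varepsilon^e$ and $D=y-\nu\omega$. From $\omega y\beta=0$ and $y^e\beta=\nu\omega^e\beta$ we get
\[
\omega'^{\,e-1}D\beta=0,\qquad
\omega'^{\,e-2}D^2\beta=\nu(1+\nu)\,\omega^e\beta=\nu\,\omega'^{\,e}\beta .
\]
Let $W'\subseteq\widetilde W$ be a smooth complete intersection of $e-2$ very ample divisors proportional to $\omega'$. It has dimension $z+2$. By weak Lefschetz, $\beta|_{W'}\ne0$ and the Gysin map is injective on $H^{z+4}(W')$. So $\omega'D\beta=0$ and $D^2\beta=\nu\omega'^{\,2}\beta$ on $W'$. Proposition \ref{index} gives $\nu\le0$.
\end{proof}

\begin{prop}\label{killed}
Let $a\in H^{2c}(X)$ be an algebraic class on a polarized variety, with $La=0$. Then $(a,a)$ is not a negative rational number.
\end{prop}

\begin{proof}
Suppose it is. Put $r=\dim X-c$. Hard Lefschetz gives $r\le c$. Also $r\geq1$, since the class of a point has positive square for the Hodge form. Replacing $X$ by $X\times\bP^1$ and $a$ by its product with the class of a point, we may assume $r<c$. Then $a^2=0$. We may also assume that $L=c_1(\sO(1))$ with $\sO(1)$ very ample.

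\emph{Step 1. Two subvarieties whose classes differ by a multiple of $a$.} Choose vector bundles $V_\pm$ such that $\operatorname{ch}(V_+)-\operatorname{ch}(V_-)$ is a nonzero multiple of $a$. For suitable $m$ and $\rho>c$ there are surjections $\sO(-m)^{\oplus\rho}\to V_\mp$, with kernels $K_\pm$. Put $E_\pm=(V_\pm\oplus K_\pm)(m+u)$, where $u>0$ is so large that the $E_\pm(-1)$ are globally generated. These bundles have rank $\rho$. Since $La=0$ and $a^2=0$, their total Chern classes are
\[
c(E_\pm)=(1+uL)^\rho\pm\kappa a,\qquad\kappa\in\Q^\times .
\]
Let $Y=X\times\bP^{\rho-c}$, of dimension $\rho+r$. Write $\eta$ for the hyperplane class of the second factor, and polarize $Y$ by $\omega=uL+\eta$. Put $a_1=\kappa a\eta^{\rho-c}$. Then $\omega a_1=0$, and $(a_1,a_1)$ is a negative rational number.

The bundles $F_\pm=E_\pm\boxtimes\sO(1)$ are ample, and their sections generate $1$-jets. So general sections have smooth zero loci $Z_\pm$ of dimension $r$, which are disjoint because $\rho>r$. We have
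\[
[Z_\pm]=\omega^\rho\pm a_1,\qquad c(\mathcal N_{Z_\pm})=(1+\omega)^\rho|_{Z_\pm},
\]
the second equality because $a$ restricts to zero in dimension $r<c$.

Each $Z_\pm$ is connected, by the usual argument for ample bundles. Indeed, $Y\setminus Z_\pm$ is the base of an affine space bundle whose total space is the complement of an ample divisor in $\bP(F_\pm)$. That total space is affine of dimension $2\rho+r-1$. Artin vanishing and duality give $H^j_c(Y\setminus Z_\pm)=0$ for $j\le r$, and $r\geq1$.

\emph{Step 2. A class to which Proposition \ref{blowup} applies.} Write $a_1=\omega^{\rho-r}t$, where $t\in H^{2r}(Y)$ is primitive and need not be algebraic. Note that $\omega^\rho t=0$. Write $ta_1=\theta\omega^{\rho+r}$. By \eqref{form}, $(-1)^r\theta$ is a negative rational number.

Let $W=Y^{r+1}$, with polarization $\Omega=\omega_0+\dots+\omega_r$, and let $Z=Z_+^{r+1}\sqcup Z_-^{r+1}$. Then $Z$ has dimension $r(r+1)$ and codimension $e=(r+1)\rho$. Writing $\wedge$ for the antisymmetrized tensor product, put
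\[
\beta=1\wedge\omega\wedge\dots\wedge\omega^{r-1}\wedge t\in H^{r(r+1)}(W).
\]
This class is nonzero. As $Z_\pm$ is connected, $t|_{Z_\pm}$ is a multiple of $\omega^r$. So on each component of $Z$, the class $\beta$ is a multiple of the Vandermonde determinant in $\omega_0,\dots,\omega_r$. Since $\omega_j^{r+1}=0$ there, this determinant is killed by every symmetric polynomial without constant term. In particular it is killed by $\Omega$ and by the Chern classes of positive degree of the normal bundle. Next,
\begin{align*}
[Z]\beta&=\sum_\pm(\omega^\rho\pm a_1)\wedge\omega^{\rho+1}\wedge\dots\wedge\omega^{\rho+r-1}\wedge(\pm\theta\omega^{\rho+r})\\
&=2(-1)^r\theta\;\omega^{\rho+1}\wedge\dots\wedge\omega^{\rho+r}\wedge a_1 .
\end{align*}
On the other hand $\Omega$ acts as a derivation, raising one exponent of $\omega$ at a time. Two of the first $r$ factors cannot cross without giving zero, so no signs occur. The largest possible total increase is $r(\rho+1)+(\rho-r)=e$. Hence
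\[
\Omega^e\beta=C\;\omega^{\rho+1}\wedge\dots\wedge\omega^{\rho+r}\wedge a_1
\]
for a positive integer $C$. So $[Z]\beta=\mu\Omega^e\beta$ with $\mu=2(-1)^r\theta/C<0$, contradicting Proposition \ref{blowup}.
\end{proof}

To reach motivated classes we use determinants. Call a homogeneous algebraic class $s$ on a polarized variety a \emph{unit} if $(s,s)\in\Q_{>0}$. Tensor products of units are units.

\begin{lem}\label{unit}
Let $k=\overline\F_p$.
\begin{enumerate}
\item[(1)] Let $X$ be polarized of dimension $d$, and let $I\subseteq\{0,\dots,d\}$ consist of integers of one parity. Put
\[
\gamma=\bigoplus_{i\in I}L^{d-i}:\ U=\bigoplus_{i\in I}H^i(X)\longrightarrow U'=\bigoplus_{i\in I}H^{2d-i}(X),
\]
and $b=\dim U$. Then $\det\gamma\in\det U^\vee\otimes\det U'\subset H^*(X^{2b})$ is a unit.
\item[(2)] For every motivated class $x$ there is a unit $s$ such that $x\otimes s$ is algebraic.
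\end{enumerate}
\end{lem}

\begin{proof}
(1) The map $\gamma$ is algebraic, because the K\"unneth projectors are. The antisymmetrizer of $U^{\otimes b}$ is a rational combination of permutations of the factors of $X^b$, in either parity. So $\det\gamma$, which is $\gamma^{\otimes b}$ composed with this projector, is algebraic. By Lemma \ref{trace}, $(\det\gamma,\det\gamma)=\det(\gamma^\dagger\gamma)$. By \eqref{form}, $\gamma^\dagger\gamma$ is a positive rational scalar on each Lefschetz component.

(2) The classes with this property include the algebraic ones, and are stable under sums, products, pullbacks and pushforwards. The operator $\Lambda$ is a rational polynomial in $L$, the K\"unneth projectors and the maps $\gamma^{-1}$ for $I=\{i\}$. So it suffices to treat $\gamma^{-1}$. In the algebraic class $\mathrm{id}_U\otimes\mathrm{id}_{U'}\otimes\gamma^{\otimes(b-1)}$, antisymmetrize the $b$ factors $U^\vee$, and also the $b$ factors $U'$. By Cramer's rule the result is a nonzero rational multiple of $\gamma^{-1}\otimes\det\gamma$, up to the order of the factors.
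\end{proof}

\begin{thm}\label{order}
For any $k$, there are a real closed field $K$ and a ring homomorphism $\chi:R\to K$ such that $\chi((x,x))\ge0$ for every motivated class $x$ on every polarized variety.
\end{thm}

\begin{proof}
Let $S\subseteq R$ be the set of finite sums $\sum(x_j,x_j)$, where the $x_j$ are homogeneous motivated classes on polarized varieties. It contains the squares, and is stable under addition and, by \eqref{mult}, under multiplication. If $-1\notin S$, then $S$ is a proper cone, and so lies in a prime cone (\cite{BCR}, \S4.3). This gives $\chi$, with $K$ a real closure of the fraction field of $\chi(R)$.

Suppose then that $\sum(x_j,x_j)=-1$. This relation involves finitely many varieties, morphisms, cycles and ample classes. Spread them out over a finitely generated $\mathbb Z[1/\ell]$-algebra and specialize to a closed point. Smooth and proper base change respects cycle classes, products, pullbacks and pushforwards, and therefore $\Lambda$. So we may assume $k=\overline\F_p$.

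Pull the $x_j$ back to the product of their varieties with a projective space, and multiply them by powers of the hyperplane class so that they have the same degree. This changes each $(x_j,x_j)$ by a positive rational factor. Every positive rational number is a sum of rational squares. So after repeating and rescaling the classes, we may assume that $x_1,\dots,x_m$ have the same degree on one variety. The fibre classes $\xi_j$ on $(\bP^1)^m$ are orthonormal, so $x=\sum x_j\otimes\xi_j$ satisfies $(x,x)=-1$. Lemma \ref{unit}(2) now gives an \emph{algebraic} class $a\in H^{2c}(X)$, on some polarized $X$, with $(a,a)\in\Q_{<0}$. After multiplying by the class of a point of a projective space, we may assume $2c\ge\dim X$.

Apply Lemma \ref{unit}(1) with $U'=\bigoplus_{j>c}H^{2j}(X)$. By Poincar\'e duality $U^\vee=U'$, so we get a unit $s\in\det U'\otimes\det U'$. Antisymmetrize $a\otimes s$ in its first $b+1$ factors. This gives an algebraic class
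\[
a'\in\det(\Q_\ell a\oplus U')\otimes\det U'\subset H^*(X^{2b+1}).
\]
Since $a$ is orthogonal to $U'$, the number $(a',a')$ is a positive rational multiple of $(a,a)(s,s)$. The operator $L$ preserves $\Q_\ell a\oplus U'$ and $U'$ and is nilpotent on them. So the polarization of $X^{2b+1}$ kills $a'$. This contradicts Proposition \ref{killed}.
\end{proof}

\section{Constraints on the transcendental eigenvalues}\label{sec3}

We now apply Theorem \ref{order} to correspondences, keeping the conventions of Section \ref{sec2}.

Let $X$ be a variety of dimension $d$, polarized by a very ample class $h$, and let $1\le i\le d$. A cycle $\Gamma$ of dimension $d$ on $X\times X$ acts by $\Gamma^*x=\pr_{1*}([\Gamma]\cdot\pr_2^*x)$. For a dominant rational map, $f^*$ and $f_*$ denote the actions of its graph and of the transposed graph.

By de Jong's theorem \cite{dJ}, every effective cycle is a positive rational combination of pushforwards of smooth varieties of the same dimension. In particular, $T^i(Y)$ is killed by the class of every cycle of dimension less than $i$ on $Y$. Clearly pullbacks preserve $T^i$.

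\begin{lem}\label{functor}
The space $T^i(X)$ is stable under every $\Gamma^*$. On it we have $(f^n)^*=(f^*)^n$ and $f_*f^*=\deg f$.
\end{lem}

\begin{proof}
Let $g:Z\to X$ with $\dim Z<i$. Then $g^*\Gamma^*$ is given by a cycle of dimension $\dim Z$ on $Z\times X$, so it kills $T^i(X)$. This proves stability.

Each of the two identities holds for cycles over a dense open subset of the first factor. So it suffices to show that a subvariety $\Gamma$ with $\pr_1(\Gamma)\ne X$ kills $T^i(X)$. Choose a smooth alteration $\Gamma'$ of $\Gamma$, with projections $p_1$ and $p_2$, such that $p_1$ factors through a variety $D$ of dimension less than $d$. Let $y\in H^{2d-i}(X)$. By hard Lefschetz on $D$, the pullback of $y$ to $D$ is divisible by the $(d-i+1)$-st power of an ample class. So $p_1^*y$ is divisible by the class of a cycle of dimension $i-1$ on $\Gamma'$. Hence $p_2^*x\cdot p_1^*y=0$ for $x\in T^i(X)$. As $y$ was arbitrary, $\Gamma^*x=0$.
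\end{proof}

Fix $\chi:R\to K$ as in the proof of Theorem \ref{order}, and let $K'=K(\sqrt{-1})$, which is algebraically closed. The ring $R[\overline\Q]\subset\overline\Q_\ell$ is integral over $R$, so $\chi$ extends to a homomorphism $R[\overline\Q]\to K'$. Identify the real algebraic numbers in $K$ with those in $\mathbb R$. The restriction of $\chi$ then becomes an embedding
\begin{equation}\label{tau}
\tau:\overline\Q\hookrightarrow\C,\qquad |\tau\alpha|^2=\chi(\alpha)\overline{\chi(\alpha)}.
\end{equation}

\begin{defn}
Let $Y$ be a polarized variety and $j\equiv i\pmod 2$. Let $M^j(Y)$ be the $R$-module of motivated maps $H^i(X)\to H^j(Y)$. Extend the form $(u,v)=\Tr(u^\dagger v)$ to a Hermitian form on $M^j(Y)\otimes_RK'$, and let $V^j(Y)$ be the quotient by its kernel.
\end{defn}

By Lemma \ref{trace} and Theorem \ref{order}, the form on $V^j(Y)$ is positive definite. The space is finite dimensional, because all sufficiently large Gram determinants already vanish in $R$. A motivated correspondence has a motivated adjoint, so it acts on these spaces by composition. Thus we have pullbacks, pushforwards, products with algebraic classes, and an action of $\mathfrak{sl}_2$ on $V^*(Y)$. Likewise $V^i(X)$ is an algebra with trace $\Tr(u)=(1,u)$.

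Let $B(Y)\subseteq V^i(Y)$ be the space of vectors whose pullback to every variety of dimension less than $i$ is zero. Pullbacks preserve these subspaces.

For a cycle $z$ of dimension $i$ on $Y$, put $q_z(u,v)=(u,w^{-1}(zv))$ on $V^i(Y)$. On decomposable tensors the underlying bilinear form is
\[
q_z(s\otimes y,\,s'\otimes y')=(s,s')\,\epsilon_i\int_Yzyy'.
\]
So $q_z$ is Hermitian and does not depend on the polarization of $Y$. For a morphism $g$ we have
\begin{equation}\label{proj}
q_z(g^*u,g^*v)=q_{g_*z}(u,v),\qquad q_z(g_*u,v)=q_{g^*z}(u,g^*v),
\end{equation}
the second formula when the source and target of $g$ have the same dimension.

\begin{lem}\label{positive}
Let $z$ be an effective cycle of dimension $i$ on $Y$.
\begin{enumerate}
\item[(1)] The form $q_z$ is positive semidefinite on $B(Y)$. It is positive definite if $z$ represents a power of the polarization.
\item[(2)] If $Y=X$, then $q_z\le(z\cdot h^i)\,q_{h^{d-i}}$ on $B(X)$.
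\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $e=\dim Y$ and $u\in B(Y)$. The class $L^{e-i+1}$ is a combination of pushforwards of varieties of dimension $i-1$, so it kills $u$. Thus $u$ is primitive, and $wu=L^{e-i}u/(e-i)!$. Therefore
\[
q_{L^{e-i}}(u,u)=(e-i)!\,(u,u),
\]
which proves the second claim. Applying this to varieties of dimension $i$ mapping onto the components of $z$, and using \eqref{proj}, proves the first.

(2) Take a finite linear projection $\pi:X\to\bP^d$ for the embedding given by $h$. It is flat, and the cycle $\pi^*\pi_*z-z$ is effective. The class of $\pi^*\pi_*z$ is $(z\cdot h^i)h^{d-i}$. Now apply (1).
\end{proof}

\begin{lem}\label{transfer}
If $\alpha$ is an eigenvalue of $\Gamma^*$ on $T^i(X)$, then there is a nonzero $u\in B(X)$ with $\Gamma^*u=\chi(\alpha)u$.
\end{lem}

\begin{proof}
By finite dimensionality, $B(X)$ is the common kernel of finitely many pullbacks $g_j^*$ to varieties of dimension less than $i$. Consider the following endomorphism of $H^i(X)$, depending on two indeterminates:
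\[
A(s,t)=\sum_j(g_j^*)^\dagger g_j^*+\big((\Gamma^*)^\dagger-s\big)(\Gamma^*-t).
\]
By Newton's identities its characteristic polynomial has coefficients in $R[s,t]$. The operator $A(s,\alpha)$ kills an $\alpha$-eigenvector in $T^i(X)\otimes\overline\Q_\ell$. So $\det A(s,\alpha)=0$ identically in $s$.

Apply $\chi$, and substitute $t=a:=\chi(\alpha)$ and $s=\bar a$. We obtain an element $A$ of the algebra $V^i(X)$, and a polynomial in one variable over $K'$ with $0$ among its roots. For every polynomial $Q$, the trace of $Q(A)$ is the sum of the values of $Q$ at these roots, with multiplicities. If $A$ were invertible, we could choose $Q$ with $Q(A)=0$ and $Q(0)=1$, vanishing at all the nonzero roots. Then $\Tr Q(A)$ would be both zero and a positive integer. So $Au=0$ for some $u\ne0$, and
\[
0=(Au,u)=\sum_j(g_j^*u,g_j^*u)+(\Gamma^*u-au,\,\Gamma^*u-au).
\]
Every term is nonnegative, so every term vanishes.
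\end{proof}

For an effective cycle $\Gamma$ of dimension $d$ on $X\times X$, let $d_1(\Gamma)$ and $d_2(\Gamma)$ be its degrees over the two factors. Put $\deg_i\Gamma=\Gamma\cdot\pr_1^*h^{d-i}\cdot\pr_2^*h^i$.

\begin{thm}\label{CS}
Let $\Gamma$ be effective, and let $\tau$ be as in \eqref{tau}. Every eigenvalue $\alpha$ of $\Gamma^*$ on $T^i(X)$ satisfies
\[
|\tau\alpha|^2\le d_1(\Gamma)\deg_i\Gamma .
\]
If $i=d$, then $|\tau\alpha|^2\le d_1(\Gamma)\,d_2(\Gamma)$.
\end{thm}

\begin{proof}
Take $u$ as in Lemma \ref{transfer}, and put $q=q_{h^{d-i}}(u,u)$. Then $q>0$ by Lemma \ref{positive}(1). Choose varieties $\Gamma_j$ of dimension $d$, with morphisms $p_{1j},p_{2j}:\Gamma_j\to X$, and rational numbers $m_j>0$, such that $\Gamma=\sum m_j(p_{1j},p_{2j})_*[\Gamma_j]$. The class $z_j=p_{1j}^*h^{d-i}$ is represented by an effective cycle, since $h$ is base point free. By \eqref{proj},
\[
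\chi(\alpha)\,q=q_{h^{d-i}}(\Gamma^*u,u)=\sum_jm_j\,q_{z_j}(p_{2j}^*u,\,p_{1j}^*u).
\]
The form $\bigoplus m_jq_{z_j}$ is positive semidefinite on $\bigoplus B(\Gamma_j)$. The Cauchy--Schwarz inequality over $K'$ and \eqref{proj} give
\[
|\tau\alpha|^2q^2\le q_{z'}(u,u)\,q_{z''}(u,u),\qquad
z'=\sum_jm_jp_{1j*}z_j,\quad z''=\sum_jm_jp_{2j*}z_j .
\]
The class of $z'$ is $d_1(\Gamma)h^{d-i}$, so the first factor is $d_1(\Gamma)q$. The cycle $z''$ is effective of degree $\deg_i\Gamma$, so the second factor is at most $(\deg_i\Gamma)q$ by Lemma \ref{positive}(2). If $i=d$, then $z''=d_2(\Gamma)[X]$. In each case, dividing by $q^2$ gives an inequality in $K$ between real algebraic numbers, which therefore holds in $\mathbb R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $\tau$ as in \eqref{tau}. By Lemma \ref{functor}, $\alpha^n$ is an eigenvalue of $(f^n)^*$ on $T^i(X)$. The graph of $f^n$ has $d_1=1$, so Theorem \ref{CS} gives
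\[
|\tau\alpha|^{2n}\le(f^n)^*h^i\cdot h^{d-i}.
\]
Taking $n$-th roots and passing to the limit gives $|\tau\alpha|^2\le\lambda_i$.

By the same lemma, $\alpha\neq0$ and $(\lambda_d/\alpha)^n$ is an eigenvalue of $(f^n)_*$. The transposed graph has $d_1=\lambda_d^n$ and $\deg_i=(f^n)^*h^{d-i}\cdot h^i$. Theorem \ref{CS} now gives $\lambda_d^2/|\tau\alpha|^2\le\lambda_d\lambda_{d-i}$. This proves (1), and (2) is the case $i=d$.

If the characteristic polynomial on a stable subspace is rational, then every Galois conjugate of $\alpha$ is also an eigenvalue on $T^i(X)$. This proves the last assertion.
\end{proof}

\begin{proof}[Proof of Corollary \ref{finite}]
Let $g:Z\to X$ with $\dim Z<i$, and enlarge $\F_q$ so that $g$ and $f$ are defined over it. By hard Lefschetz, $H^i(Z)$ is the image of $H^{i-2}(Z)(-1)$. Its Frobenius eigenvalues are therefore divisible by $q$. Hence $H^i_{<1}(X)\subseteq T^i(X)$.

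This subspace is stable under $f^*$, which commutes with Frobenius. By \cite{De1}, the projector onto it is a polynomial in Frobenius with rational coefficients. So by \cite{KM} the characteristic polynomial of $f^*$ on it is rational, and Theorem \ref{main} gives (1).

If $f$ is birational and $i=d$, the eigenvalues are algebraic integers all of whose conjugates have absolute value one. By Kronecker's theorem they are roots of unity. Their degrees are at most $\dim H^d(X)$, so as $f$ varies they lie in a fixed finite set. The proof of Lemma \ref{functor} shows that $\operatorname{Bir}(X)$ acts on $H^d_{<1}(X)$. Each absolutely irreducible constituent of this action has finitely many traces, hence finite image by Burnside's theorem. This proves (2).

For a surface, $H^2(X)/\NS(X)^\perp$ is dual to $\NS(X)\otimes\Q_\ell$, and $f^*$ acts on it by the transpose of $f_*$. So the characteristic polynomial of $f^*$ on $\NS(X)^\perp=T^2(X)$ is rational, and the same argument applies.
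\end{proof}

Our first example shows that neither bound can be improved.

\begin{ex}\label{sharp}
Let $E$ be an ordinary elliptic curve over $\F_q$, and let $X=E^d$. Let $f$ be given by a nonsingular integer matrix with eigenvalues $a_1,\dots,a_d$, in order of decreasing absolute value. Lifting $E$ to characteristic zero shows that $\lambda_i=|a_1\cdots a_i|^2$. If $\pi$ is an eigenvalue of Frobenius on $H^1(E)$, then $\pi^i$ is not divisible by $q$. On the $\pi^i$-eigenspace in $H^i(X)$, the eigenvalues of $f^*$ are the products of $i$ of the $a_j$ with distinct indices. The largest and smallest of these attain the two bounds.
\end{ex}

The second shows that one has to restrict to the transcendental part.

\begin{ex}
Take $d=2$ and $f(x,y)=(2x+y,\,x+y)$ in Example \ref{sharp}. Then $\lambda_2=1$, but $f^*$ has the eigenvalue $(7+3\sqrt5)/2$ on the N\'eron--Severi group.
\end{ex}

The embedding $\tau$ enters only through the choice of $\chi$. If $R=\Q$, as is the case in characteristic zero, then every embedding arises in this way. Theorems \ref{main} and \ref{CS} then hold on all of $T^i(X)$ for every $\tau$. We have neither proved nor used this equality in characteristic $p$. Our inequalities correspond to the bound for $H^{i,0}$ over $\C$. For classes of coniveau exactly $c$ one expects the bound $\sqrt{\lambda_c\lambda_{i-c}}$, and the argument above does not give this when $c>0$.

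\end{document}
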